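\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A quadratic bound for the connecting and fibering genus\\ of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a curve joining two very general points of an {\em arbitrary} complex abelian variety of dimension $n$ has geometric genus at least $n^2/144$. The same bound holds for the general fibre of any rational fibration of a simple abelian variety into curves.
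\end{abstract}

\section{Introduction}

One way to measure the birational complexity of a variety is to ask for the least genus of curves that sweep it out in a prescribed manner. This article deals with two invariants of this kind, and bounds them from below on abelian varieties without any hypothesis of generality.

Let $X$ be a smooth projective variety of dimension $n\geq 2$. A {\em family of curves} on $X$ consists of a smooth projective family $\cC\to B$ of connected curves over a smooth variety, together with a morphism $u:\cC\to X$. It is {\em covering} if $u$ is dominant, {\em connecting} if $\cC\times_B\cC\to X\times X$ is dominant, and a {\em fibration} if $u$ is birational. The least genus of a connecting family is the {\em connecting genus} of $X$ (the $2$-connecting genus of \cite{CLM}). The least genus of a fibration is its {\em fibering genus} \cite{Voi}.

We begin with the connecting genus. Improving on a result of Arapura and Archava \cite{AA}, Chen, Lazarsfeld and Moretti \cite{CLM} proved that curves through $p$ general points of a variety of non-negative Kodaira dimension have genus $g\geq (n-1)p-(n-2)$. For connecting families this reads
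\begin{equation}\label{eq-CLM}
g\geq n.
\end{equation}
They do not expect their bound to be optimal in general, although equality holds in (\ref{eq-CLM}) for Calabi--Yau double covers of $\PP^n$. On an abelian variety $A$, it only expresses the fact that a connecting curve generates $A$.

For the same reason, (\ref{eq-CLM}) holds for the fibrations of a simple abelian variety. When the base is uniruled, Xiao's theorem on linear pencils \cite{Xiao}, applied over a rational curve through a general point, improves it to
\begin{equation}\label{eq-Xiao}
g\geq 2n-1.
\end{equation}

Much more is true if $A$ is very general of dimension $n\geq4$. In that case Pirola \cite{Pir} showed that every curve on $A$ satisfies
\begin{equation}\label{eq-Pirola}
g>\frac{n(n-1)}{2}.
\end{equation}
His proof deforms $A$, and the statement fails for special abelian varieties, since a Jacobian is covered by curves of genus $n$. To our knowledge, all the available bounds that apply to every (simple) abelian variety are linear in $n$. This leaves the following question.

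\begin{que}\label{question}
Does the connecting genus grow superlinearly with the dimension, uniformly over all abelian varieties? Does the fibering genus, over all simple ones?
\end{que}

We answer both parts affirmatively, by means of the following

\begin{thm}\label{main}
Let $u:\cC\to A$ be a family of curves of genus $g$ on an abelian variety $A$. Then the image of the difference map
\[
\delta:\cC\times_B\cC\longrightarrow A,\qquad \delta(x,y)=u(x)-u(y),
\]
has dimension at most $12\sqrt{g}$.
\end{thm}

If a connecting family on $X$ is composed with the Albanese map $a$, the image of $\delta$ is dense in $a(X)-a(X)$. Hence we get

\begin{cor}\label{cor-conn}
A smooth projective variety of Albanese dimension $n$ has connecting genus at least $n^2/144$. This applies in particular to every abelian variety of dimension $n$.
\end{cor}

A fibration is never a connecting family. On a simple abelian variety, however, its difference map is still dominant, which gives

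\begin{cor}\label{cor-fib}
Every simple abelian variety of dimension $n\geq2$ has fibering genus at least $n^2/144$.
\end{cor}

Thus the order of magnitude of (\ref{eq-Pirola}) persists, for these two invariants, on special abelian varieties such as Jacobians. Corollary \ref{cor-conn} improves (\ref{eq-CLM}) for $n>144$, and Corollary \ref{cor-fib} improves (\ref{eq-Xiao}) for $n\geq288$. We have not optimized the constant, and we do not determine the exact order of growth (see Remark \ref{rmk-upper}).

The proof of Theorem \ref{main} takes place on the square $S=C\times C$ of the geometric generic fibre. Since $\delta$ contracts the diagonal $\Delta$, the $q$-forms pulled back from $A$ vanish along $\Delta$ to order at least $q-1$. If $K_S-(q-1)\Delta$ were nef, its self-intersection would give $4g\geq(q+1)^2$. The difficulty is that these forms may also vanish along other negative curves. We record all their zeros in a chain of nef divisors (Proposition \ref{pro-chain}). Then we show that the negative curves of small degree are controlled by a single covering $C\to C_0$ (Theorem \ref{thm-cover}), and that some forms of large degree survive the trace to $C_0\times C_0$ (Lemma \ref{lem-trace}). Fibrations are treated in the last section.

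Several ingredients come from earlier work. Exterior products of $1$-forms along a fibre are the adjoint forms of Collino--Pirola \cite{CP} and Pirola--Zucconi \cite{PZ}. The vanishing along $\Delta$ is the counterpart of the determinant argument of \cite{CLM}. Traces of forms were used to bound degrees of irrationality by Alzati and Pirola \cite{AP}. The proof of Theorem \ref{thm-cover} adapts to correspondences the method of atoms from graph theory and additive combinatorics (see Hamidoune \cite{Ham} and the exposition in \cite{Tao}).

\medskip

\textbf{Conventions and notation:} Varieties are irreducible and complex unless another ground field is named. We fix an abelian variety $A$ with Lie algebra $V$, and an algebraically closed field $\KK$ of finite transcendence degree over $\CC$. In Section \ref{sect-prel}, $C$ is a smooth projective curve over $\KK$ of genus $g\geq2$. On $S=C\times_{\KK}C$ we denote by $p_1,p_2$ the projections, by $F_1,F_2$ the classes of their fibres, and we put $F=F_1+F_2$. Thus $F^2=2$ and $K_S\equiv(2g-2)F$. A divisor on $S$ is {\em horizontal} if no component of it is a fibre of $p_1$ or $p_2$. If $Z\cdot F_1=Z\cdot F_2$, we call this number the {\em degree} of $Z$.

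\section{Preliminaries}\label{sect-prel}

This section contains the two tools for the proof. The first one concerns the zeros of differential forms on $S$. The second one is a statement about an arbitrary curve, and does not involve $A$.

\subsection{Absolute differentials}

For a smooth $\KK$-variety $T$, write $\Omega_T=\Omega_{T/\CC}$ and $\Omega^q_T=\bigwedge^q\Omega_T$. These are vector bundles, and there is an exact sequence
\begin{equation}\label{eq-abs}
0\longrightarrow \Omega_{\KK/\CC}\otimes_{\KK}\cO_T\longrightarrow\Omega_T\longrightarrow\Omega_{T/\KK}\longrightarrow0.
\end{equation}
If $T$ is the geometric generic fibre of a family, $\Omega_T$ is the pull-back of the cotangent bundle of the total space. Taking exterior powers in (\ref{eq-abs}) gives the following fact, valid in any genus.

\begin{lem}\label{lem-filt}
Each $\Omega^q_S$ has a filtration by subbundles whose successive quotients are among the line bundles $\cO_S$, $p_1^*\omega_C$, $p_2^*\omega_C$ and $\omega_S$.
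\end{lem}

For a $\CC$-morphism $a:T\to A$, let $da\in H^0(T,V\otimes\Omega_T)$ be the pull-back of the invariant $V$-valued $1$-form of $A$. It is additive in $a$. We regard it locally as a matrix, and denote by $\rk da$ its generic rank. Because the characteristic is zero, $\rk da$ is the dimension of the closure of $a(T)$ in $A$.

We will compute in the sheaf of rings $\bigoplus_q\bigwedge^qV\otimes\Omega^q_T$, with product
\[
(v\otimes\alpha)(v'\otimes\alpha')=(v\wedge v')\otimes(\alpha\wedge\alpha').
\]
It is commutative, since the two signs cancel. For a section $M$ of $V\otimes\Omega_T$, the coefficients of $M^q$ are $q!$ times the $q\times q$ minors of $M$. In particular
\begin{equation}\label{eq-nilp}
M^q=0\quad\Longleftrightarrow\quad \rk M<q.
\end{equation}

Now let $u:C\to A$ be a $\CC$-morphism, and set
\[
\delta=u\circ p_1-u\circ p_2,\qquad M=d\delta,\qquad n=\rk M.
\]
For an irreducible curve $\Gamma\subset S$, the matrix $M$ has a Smith normal form over the discrete valuation ring $\cO_{S,\Gamma}$. Let $e_1(\Gamma)\leq\dots\leq e_n(\Gamma)$ be the valuations of its non-zero entries. Then $M^q$ vanishes along $\Gamma$ to order exactly $e_1(\Gamma)+\dots+e_q(\Gamma)$.

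\begin{df}
For $1\leq q\leq n$ we define the divisors
\[
Z_q=\sum_\Gamma e_q(\Gamma)\,\Gamma\qquad\text{and}\qquad P_q=K_S-(Z_1+\dots+Z_q).
\]
We also put $Z_0=0$ and $P_0=K_S$.
\end{df}

A curve $\Gamma$ is a component of $Z_q$ if and only if $M$ has rank less than $q$ at the generic point of $\Gamma$. In that case
\begin{equation}\label{eq-rank}
\rk d(\delta\circ\xi)<q\quad\text{for every smooth $\KK$-curve $T$ and every $\KK$-morphism $\xi:T\to\Gamma$.}
\end{equation}

\begin{pro}\label{pro-chain}
The divisors $Z_0\leq Z_1\leq\dots\leq Z_n$ are invariant under the exchange of the factors of $S$. Moreover:
\begin{enumerate}
\item[(a)] $P_q$ is nef for $0\leq q\leq n$;
\item[(b)] $Z_q\geq\Delta$ for $q\geq2$;
\item[(c)] $Z_q$ is horizontal if $2(q-1)<n$.
\end{enumerate}
\end{pro}

\begin{proof}
The first assertion holds because exchanging the factors replaces $\delta$ by $-\delta$.

(a) Put $Y=Z_1+\dots+Z_q$ and let $\Gamma$ be an irreducible curve. Viewed as a section of $\bigwedge^qV\otimes\Omega_S^q(-Y)$, the power $M^q$ is not identically zero on $\Gamma$. Hence $L(-Y)_{|\Gamma}$ has a non-zero section for one of the four line bundles $L$ of Lemma \ref{lem-filt}. It follows that $Y\cdot\Gamma\leq L\cdot\Gamma\leq K_S\cdot\Gamma$.

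(b) Since $\delta_{|\Delta}=0$, the restriction $M_{|\Delta}$ takes values in the tensor product of $V$ with the conormal line bundle of $\Delta$. Its rank is therefore at most $1$.

(c) Suppose that $C\times\{c\}$ is a component of $Z_q$ for some $c\in C(\KK)$. By (\ref{eq-rank}), the morphism $u'=u-u(c)$ has $\rk du'\leq q-1$. As $\delta=u'\circ p_1-u'\circ p_2$, we get $n\leq2(q-1)$. The fibres of $p_1$ are excluded by symmetry.
\end{proof}

We will also need the trace. If $\Pi:T\to T_0$ is a finite surjective morphism of smooth complex varieties, summing a regular $q$-form over the sheets of $\Pi$ gives a regular $q$-form on $T_0$ (see \cite{Gri}). The same holds for sections of $\Omega^q_T$ when $\Pi$ is a finite surjective morphism of smooth $\KK$-varieties. Indeed, all the data spread out over a smooth complex variety whose function field has algebraic closure $\KK$.

\subsection{Correspondences of small degree}

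Set
\begin{equation}\label{eq-lambda}
\lambda=4+\sqrt{8g+8},\qquad\text{so that}\qquad \lambda(\lambda-8)=8(g-1).
\end{equation}
To a finite morphism $\pi:C\to C_0$ of degree $k\geq1$ onto a smooth $\KK$-curve of genus $g_0$ we attach
\[
\Pi=\pi\times\pi:S\to S_0=C_0\times_{\KK}C_0,\qquad U=\Pi^*\Delta_0,\qquad \kappa=k(2g_0-2),
\]
where $\Delta_0$ is the diagonal of $S_0$. The divisor $U$ is reduced and horizontal of degree $k$. We have $\Pi^*K_{S_0}\equiv\kappa F$, and $\kappa\leq2g-2$ by Riemann--Hurwitz. If $0\leq U'\leq U$ has degree $k'$, the projection formula gives
\begin{equation}\label{eq-proj}
U\cdot U'=-k'\kappa.
\end{equation}

\begin{thm}\label{thm-cover}
There is a finite morphism $\pi:C\to C_0$, possibly an isomorphism, with the following properties.
\begin{enumerate}
\item[(a)] If $Z\geq\Delta$ is a horizontal divisor of degree $a\leq\lambda/2$, then $-Z^2\geq k\kappa-2\lambda a$.
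\item[(b)] If $U=U'+U''$ with $U'$ and $U''$ effective and non-zero, then $U'\cdot U''\geq\frac34\lambda k$.
\end{enumerate}
\end{thm}

\begin{proof}
We will obtain $U$ by minimizing a function of correspondences. To be able to move a correspondence by Galois automorphisms, we work with its individual branches.

Let $\LL$ be an algebraic closure of $\KK(C)$, let $x\in C(\LL)$ be the tautological point, and let $\mathcal X=C(\LL)\setminus C(\KK)$. The group $G=\Aut(\LL/\KK)$ acts transitively on $\mathcal X$. Denote by $G_x$ the stabilizer of $x$. By a {\em cycle} we mean a finite sum $Z=\sum m_y\,y$ of points of $\mathcal X$ with non-negative integer coefficients. Choose a smooth projective $\KK$-curve $T$ with $\KK(T)\subset\LL$ such that $x$ and the points of $Z$ are given by morphisms $T\to C$. Let $Z_T\subset T\times C$ be the corresponding sum of graphs. The numbers
\[
|Z|=\sum m_y,\qquad h(Z)=\frac{\sum m_y\deg y}{\deg x},\qquad Z^2=\frac{Z_T^2}{\deg x}
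\]
are independent of $T$. For $\sigma\in G$ and $t=h(\sigma x)$ they satisfy
\begin{equation}\label{eq-scale}
|\sigma Z|=|Z|,\qquad h(\sigma Z)=t\,h(Z),\qquad(\sigma Z)^2=t\,Z^2.
\end{equation}
The $G_x$-invariant cycles are the effective horizontal divisors on $S$, identified with their fibres over $x$ under $p_1$. For these, $|Z|=Z\cdot F_1$, $h(Z)=Z\cdot F_2$, and $Z^2$ is the usual self-intersection. The cycle $x$ corresponds to $\Delta$.

Define
\[
\psi(Z)=-Z^2+\lambda\bigl(|Z|+h(Z)\bigr).
\]
The Castelnuovo--Severi inequality on $T\times C$ (\cite{Har}, Exercise V.1.9) says that $Z^2\leq2|Z|\,h(Z)$. Hence
\begin{equation}\label{eq-CS}
\psi(Z)\geq\lambda|Z|+(\lambda-2|Z|)\,h(Z).
\end{equation}
Write $Z\vee Z'$ and $Z\wedge Z'$ for the coefficientwise maximum and minimum. Distinct graphs have non-negative intersection, so
\begin{equation}\label{eq-sub}
\psi(Z\vee Z')+\psi(Z\wedge Z')\leq\psi(Z)+\psi(Z').
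\end{equation}

Call $Z$ {\em admissible} if $Z\geq x$ and $|Z|\leq\lambda/2$, and let $\psi_0>0$ be the infimum of $\psi$ on admissible cycles. Call an admissible cycle {\em small} if $\psi(Z)\leq\lambda^2/4$. By (\ref{eq-lambda}) we have $\psi(x)=2g-2+2\lambda=\lambda^2/4$, so $x$ is small. By (\ref{eq-CS}), every small cycle satisfies
\begin{equation}\label{eq-small}
|Z|\leq\lambda/4\qquad\text{and}\qquad h(Z)\leq\lambda/2.
\end{equation}

\smallskip
\textit{Step 1: the infimum is attained.} If $\psi_0=\lambda^2/4$, it is attained by $x$. Otherwise, let $Z$ be small with $\psi(Z)\leq\psi_0+\epsilon$, and suppose that $\sigma Z\neq Z$ for some $\sigma\in G_x$. The cycle $Z\vee\sigma Z$ is admissible by (\ref{eq-small}). So (\ref{eq-sub}) shows that the strictly smaller admissible cycle $Z\wedge\sigma Z$ has $\psi\leq\psi_0+2\epsilon$. If $\epsilon$ is small enough we can repeat this, and after fewer than $\lambda$ steps we reach a $G_x$-invariant small cycle with $\psi\leq\psi_0+2^\lambda\epsilon$. On invariant small cycles the numbers $|Z|$, $h(Z)$ and $Z^2$ are bounded integers, so $\psi$ takes finitely many values on them. One of these values must be $\psi_0$.

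\smallskip
\textit{Step 2: there is a smallest minimizer $U$, and it is a symmetric divisor.} By (\ref{eq-sub}) and (\ref{eq-small}), the admissible cycles with $\psi=\psi_0$ are closed under $\wedge$. Let $U$ be the smallest one. Being unique, it is $G_x$-invariant, hence a divisor on $S$. Its transpose $U^t$ is admissible by (\ref{eq-small}), and $\psi(U^t)=\psi(U)$. Thus $U\leq U^t$, and therefore $U=U^t$.

\smallskip
\textit{Step 3: if $\sigma\in G$ and $\sigma x$ is a point of $U$, then $\sigma U=U$ and $h(\sigma x)=1$.} Assume first that $t=h(\sigma x)\geq1$. Write $U\wedge\sigma U=\sigma Z$. Then $x\leq Z\leq U$, so $Z$ is admissible. Since $U\vee\sigma U$ is also admissible, (\ref{eq-sub}) gives $\psi(\sigma Z)\leq\psi(\sigma U)$. By (\ref{eq-scale}) this reads
\[
t\,\psi(Z)-(t-1)\lambda|Z|\leq t\,\psi_0-(t-1)\lambda|U|.
\]
As $|Z|\leq|U|$, we get $\psi(Z)\leq\psi_0$, so $Z=U$. Hence $\sigma U\leq U$. Equality holds because $|\sigma U|=|U|$, and then $t=1$ by (\ref{eq-scale}).

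In particular no point of $U$ has $h>1$. On the points of a component $\Gamma$ of $U$, the value of $h$ is $(\Gamma\cdot F_2)/(\Gamma\cdot F_1)$, and transposition inverts this ratio. By Step 2, no point of $U$ has $h<1$ either.

\smallskip
\textit{Step 4: $U$ comes from a covering.} By Step 3, the stabilizer of $U$ acts transitively on its points. So $U=mU_1$ with $U_1$ reduced, of some degree $k$. Using $U_1^2\leq2k^2$ we find
\[
\psi(U)-\psi(U_1)\geq2k(m-1)\bigl(\lambda-(m+1)k\bigr).
\]
Since $(m+1)k\leq2|U|\leq\lambda/2$, minimality forces $m=1$.

The divisor $U$ defines a non-constant morphism from $C$ to its $k$-th symmetric product, which sends $\sigma x$ to $\sigma U$. Let $\pi:C\to C_0$ be the induced map to the normalization of the image. By Step 3, a point $y\in\mathcal X$ satisfies $\pi(y)=\pi(x)$ exactly when it belongs to $U$. Thus $\pi$ has degree $k$ and $U=\Pi^*\Delta_0$. Moreover, by (\ref{eq-proj}), (\ref{eq-CS}) and $k\leq\lambda/4$,
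\[
\psi_0=k\kappa+2\lambda k\geq\tfrac32\lambda k.
\]

\smallskip
Property (a) now follows from $\psi(Z)\geq\psi_0\geq k\kappa$. For (b), we may assume that $U'$ has degree $k'\leq k/2$. Choose $\sigma\in G$ such that $\sigma x$ is a point of $U'$. By Step 3, $\sigma^{-1}U'$ is an admissible cycle with the same value of $\psi$ as $U'$. Using (\ref{eq-proj}) we obtain
\[
\psi_0\leq\psi(U')=k'\kappa+U'\cdot U''+2\lambda k'=\frac{k'}{k}\,\psi_0+U'\cdot U''.
\]
Hence $U'\cdot U''\geq\psi_0/2\geq\frac34\lambda k$.
\end{proof}

\section{The Main Theorem}

We now combine the two constructions. Keep the notation of Section \ref{sect-prel}, let $\pi:C\to C_0$ be given by Theorem \ref{thm-cover}, and put
\[
\rho=1+\left\lfloor\frac23(\lambda-8)\Bigl(1-\frac1k\Bigr)\right\rfloor.
\]
The first lemma shows that differences of points in the same fibre of $\pi$ sweep out only a small part of $A$.

\begin{lem}\label{lem-rank}
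The matrix $M$ has rank at most $\rho$ along every component of $U$.
\end{lem}

\begin{proof}
We may assume $n\geq\rho+1$. For $0\leq q\leq n$, let $U_q$ be the sum of those components of $U-\Delta$ which are not components of $Z_q$. Put $s_q=U_q\cdot P_q$. Then $s_q\geq0$ because $P_q$ is nef, and $s_0=4(k-1)(g-1)$. Since $U_q\leq U_{q-1}$ and $P_{q-1}$ is nef,
\[
s_q=U_q\cdot P_{q-1}-U_q\cdot Z_q\leq s_{q-1}-U_q\cdot Z_q.
\]
The divisors $U_q$ and $Z_q$ have no common component, so $U_q\cdot Z_q\geq0$. If $q\geq2$, then $Z_q\geq U-U_q\geq\Delta$. If in addition $U_q\neq0$, Theorem \ref{thm-cover}(b) gives $U_q\cdot Z_q\geq\frac34\lambda k$.

Suppose that $U_{\rho+1}\neq0$. Adding these inequalities for $1\leq q\leq\rho+1$ yields $\frac34\lambda k\rho\leq4(k-1)(g-1)$. By (\ref{eq-lambda}) this means $\rho\leq\frac23(\lambda-8)(1-\frac1k)$, which is false. So every component of $U$ is a component of $Z_{\rho+1}$.
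\end{proof}

The second lemma uses this to descend to $S_0$, losing at most $4\rho$ in the order of vanishing.

\begin{lem}\label{lem-trace}
Let $r\geq2$ be an integer such that $2(r-1)<n$ and $m:=n-4\rho-r+1>0$. Then $\kappa>0$, and $\kappa F-mZ_r$ is numerically equivalent to an effective divisor.
\end{lem}

\begin{proof}
Let $\theta_N=\Tr_\Pi(M^N)\in H^0(S_0,\bigwedge^NV\otimes\Omega^N_{S_0})$. We will compute it on an \'etale cover. Let $C^\circ\subset C$ be the preimage of the complement of the branch locus of $\pi$. Choose a connected finite \'etale cover $\xi_1:\widetilde C\to C^\circ$ over which the $k$ points of the fibres of $\pi$ are given by morphisms $\xi_1,\dots,\xi_k:\widetilde C\to C^\circ$. Pull everything back to $\widetilde S=\widetilde C\times_{\KK}\widetilde C$ by $\xi_1\times\xi_1$. There we have
\begin{equation}\label{eq-trace}
\theta_N=\sum_{i,j=1}^k(M+E_{ij})^N,\qquad
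E_{ij}=p_1^*\,d(u\xi_i-u\xi_1)-p_2^*\,d(u\xi_j-u\xi_1).
\end{equation}
Each $(\xi_i,\xi_1)$ maps $\widetilde C$ into a component of $U$. By Lemma \ref{lem-rank} and (\ref{eq-rank}), both terms of $E_{ij}$ have rank at most $\rho$. So (\ref{eq-nilp}) gives
\begin{equation}\label{eq-E}
E_{ij}^{2\rho+1}=0.
\end{equation}

\textit{Claim:} $\theta_N\neq0$ for some $N$ with $n-2\rho\leq N\leq n$.

Indeed, for $N$ in this range the polynomials $(1+t)^N$ form a basis of $\mathbb Q[t]/(t^{2\rho+1})$. So there are rational numbers $c_N$ such that $\sum c_N(1+t)^N\equiv1$ modulo $t^{2\rho+1}$. Making this identity homogeneous of degree $n$ and using (\ref{eq-E}), we get $\sum_Nc_NM^{n-N}(M+E_{ij})^N=M^n$. Summing over $i$ and $j$ gives
\[
\sum_Nc_NM^{n-N}\theta_N=k^2M^n\neq0,
\]
which proves the claim.

Fix such an $N$. By (\ref{eq-trace}), (\ref{eq-E}) and the binomial formula, on $\widetilde S$ the form $\theta_N$ is the product of $M^{n-4\rho}$ with a regular section. By Proposition \ref{pro-chain}(c), every component $\Gamma$ of $Z_r$ meets $C^\circ\times C^\circ$. Hence $\Pi^*\theta_N$ vanishes along $\Gamma$ to order at least
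\[
e_1(\Gamma)+\dots+e_{n-4\rho}(\Gamma)\geq m\,e_r(\Gamma).
\]
So the bundle $(\Pi^*\Omega^N_{S_0})(-mZ_r)$ has a non-zero section. By Lemma \ref{lem-filt} applied to $S_0$, one of the classes
\[
-mZ_r,\qquad\kappa F_1-mZ_r,\qquad\kappa F_2-mZ_r,\qquad\kappa F-mZ_r
\]
is effective. Since $Z_r\geq\Delta$, intersecting with $F_1$ and $F_2$ rules out the first three and shows that $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\KK$ be an algebraic closure of $\CC(B)$, and let $u:C\to A$ be the geometric generic fibre of the family. The dimension of the image of the difference map is $n=\rk M$. Assume that
\[
n>12\sqrt g.
\]
The map $\delta$ factors through a homomorphism $J(C)\to A_{\KK}$. Its image is an abelian subvariety of dimension at most $g$, and every abelian subvariety of $A_\KK$ is defined over $\CC$. So $n\leq g$. It follows that $g>144$ and $\lambda>32$, and the previous results apply to $C$.

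We first fix the parameters. Since $\lambda>32$ we have $2\lambda\leq\frac83(\lambda-8)$, and therefore
\[
4\rho+\frac{2\lambda}{k}\leq4+\frac83(\lambda-8)=\frac83\sqrt{8g+8}-\frac{20}{3}<8\sqrt g-1.
\]
Take $r=1+\lceil2\sqrt g\,\rceil$ and $m=n-4\rho-r+1$. Then $2(r-1)<n$, and
\begin{equation}\label{eq-param}
r-1\geq2\sqrt g,\qquad m-\frac{2\lambda}{k}>2\sqrt g.
\end{equation}
By Lemma \ref{lem-trace}, $\kappa>0$ and the class $\kappa F-mZ_r$ is effective. We will intersect it with two nef classes.

Intersecting with $F_1$ shows that for $2\leq q\leq r$ the horizontal divisor $Z_q\leq Z_r$ has degree at most
\[
\frac{\kappa}{m}\leq\frac{2g-2}{2\sqrt g}<\frac\lambda2.
\]
As $Z_q\geq\Delta$, Theorem \ref{thm-cover}(a) gives
\begin{equation}\label{eq-neg}
-Z_q^2\geq k\kappa-\frac{2\lambda\kappa}{m}=\frac{k\kappa}{m}\Bigl(m-\frac{2\lambda}{k}\Bigr).
\end{equation}
On the other hand, $P_{q-1}$ is nef and $Z_q\geq Z_{q-1}$, so
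\[
Z_q\cdot P_q=Z_q\cdot P_{q-1}-Z_q^2\geq Z_{q-1}\cdot P_{q-1}-Z_q^2.
\]
Adding these inequalities for $2\leq q\leq r$, and using $Z_1\cdot P_1\geq0$, (\ref{eq-neg}) and (\ref{eq-param}), we obtain
\begin{equation}\label{eq-lower}
m\,Z_r\cdot P_r\geq k\kappa\,(r-1)\Bigl(m-\frac{2\lambda}{k}\Bigr)>4g\kappa.
\end{equation}

Intersecting $\kappa F-mZ_r$ with $P_r$ instead, we find
\[
m\,Z_r\cdot P_r\leq\kappa\,F\cdot P_r\leq\kappa\,F\cdot K_S=4(g-1)\kappa.
\]
This contradicts (\ref{eq-lower}).
\end{proof}

\begin{rmk}
Corollary \ref{cor-conn} has no analogue with the Albanese dimension replaced by the dimension of a variety of non-negative Kodaira dimension. On a double cover of $\PP^n$ branched along a smooth hypersurface of degree $2n+2$, the preimages of general lines form a connecting family of genus $n$.
\end{rmk}

\begin{rmk}\label{rmk-upper}
We do not claim that the exponent $2$ is optimal. The best constructions we know have exponential genus. For example, let $A=E_1\times\dots\times E_n$ be a product of elliptic curves, and let $a,b\in A$ be general. Choose double covers $E_i\to\PP^1$ sending $a_i$ to $0$ and $b_i$ to $\infty$, with $4n$ distinct branch points. Their fibre product is a smooth connected curve through $a$ and $b$, of genus $1+(n-1)2^n$.
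\end{rmk}

\section{Fibrations into curves}

It remains to deduce Corollary \ref{cor-fib}. A covering family alone is not enough to apply Theorem \ref{main} with profit: for the translates of a fixed curve, the image of $\delta$ has dimension at most two. The additional input for a fibration is that its base has no holomorphic forms. We state this step for an arbitrary total space. It applies for instance to every fibration into curves over a rationally connected base.

\begin{pro}\label{pro-fib}
Let $f:X\to B$ be a surjective morphism of smooth projective varieties, with $\dim X\geq2$, whose general fibre is a connected curve of genus $g$. Suppose that $H^0(B,\Omega_B^q)=0$ for all $q>0$. If $X$ has Albanese dimension $n$, then $g\geq n^2/144$.
\end{pro}

\begin{proof}
Let $u:X\to A$ be the Albanese map, let $\KK$ be an algebraic closure of $\CC(B)$, and let $C$ be the geometric generic fibre of $f$. On $C$ we have $\rk du=n$.

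Choose a smooth very ample divisor $Y\subset X$. It is generically finite over $B$, of some degree $l$, and finite outside a closed subset of codimension at least two in $B$. For $q>0$, the trace of any regular $q$-form on $Y$ thus extends to a regular form on $B$, and so it vanishes. Let $c_1,\dots,c_l\in C(\KK)$ be the points cut out by $Y$, and put $M_j=d(u(c_j))\in V\otimes\Omega_{\KK/\CC}$. The vanishing of the traces means that
\[
\sum_{j=1}^lM_j^q=0\qquad\text{for all }q>0.
\]
By the binomial formula, on $C$ we get
\[
\sum_{j=1}^l(du-M_j)^n=l\,(du)^n\neq0.
\]
By (\ref{eq-nilp}), some $u-u(c_j):C\to A$ has an image whose closure has dimension at least $n$. This morphism is the restriction of $\delta$ to $C\times\{c_j\}$. Theorem \ref{main}, applied to the family of smooth fibres of $f$, now gives $n\leq12\sqrt g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fib}]
After compactifying and resolving, a fibration of $A$ into curves of genus $g$ becomes a morphism $f:X\to B$ of smooth projective varieties, together with a birational morphism $u:X\to A$. By Proposition \ref{pro-fib}, it is enough to show that every $\beta\in H^0(B,\Omega^q_B)$ with $q>0$ is zero.

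Since $u$ is birational, $f^*\beta=u^*\alpha$ for an invariant form $\alpha\in\bigwedge^qV^\vee$. Let $\Gamma\subset A$ be the image of a general fibre of $f$. The contraction of $\alpha$ with the tangent vector to $\Gamma$ at a general point is zero. As $A$ is simple, the differences of points of $\Gamma$ generate $A$, so these tangent vectors span $V$. Hence $\alpha=0$, and $\beta=0$.
\end{proof}

\begin{rmk}
Simplicity was only used to ensure that the general fibre is not contained in a translate of a proper abelian subvariety. The bound holds for every fibration with this property, on any abelian variety. Some such condition is needed, since a product $E\times A'$ with $E$ an elliptic curve has fibering genus $1$.
\end{rmk}

\end{document}
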